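\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\def\R{{\bf R}}
\def\C{{\bf C}}
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\fg{\mathfrak{g}}
\def\EE{\mathcal{E}}
\def\HH{\mathcal{H}}
\def\sR{\mathsf{R}}
\def\bx{{\bf x}}
\def\e{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\operatorname{tr}}
\def\Ad{\operatorname{Ad}}
\def\rk{\operatorname{rank}}

\newtheorem{lem}{Lemma}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{lemc}{Lemma C}

\title{Spectral gap bounds for arbitrary dense subgroups\\
of compact simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a symmetric probability measure whose finite support generates
a dense subgroup of a compact simple Lie group with $t$ roots.
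We prove that the spectral gap of $\mu$ in the irreducible representation
of highest weight $\lambda$ is at least $(\log|\lambda|)^{-t/(t+1)-o(1)}$.
No algebraicity, Diophantine or genericity assumption is made.
For $SU(2)$ the exponent is $2/3$.
\end{abstract}

\section{Introduction}

Let $G$ be a compact connected Lie group whose Lie algebra $\fg$ is simple.
For a dominant weight $\lambda$, let $(\pi_\lambda,V_\lambda)$ be the
irreducible unitary representation of highest weight $\lambda$.
A finitely supported probability measure $\mu$ on $G$ gives the operators
\[
\pi_\lambda(\mu)=\sum_g\mu(g)\pi_\lambda(g),
\]
and the numbers $1-\|\pi_\lambda(\mu)\|$ govern how fast the random walk
driven by $\mu$ equidistributes at scale $1/|\lambda|$.
Throughout, $\mu$ is symmetric and its support generates a dense subgroup
$\Gamma<G$.
The spectral gap conjecture asserts that $1-\|\pi_\lambda(\mu)\|$ is then
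bounded away from zero for $\lambda\ne0$.
For $SU(2)$ the problem was studied by Gamburd, Jakobson and Sarnak
\cite{GJS}.

The conjecture is known when the generators have algebraic entries.
This is due to Bourgain and Gamburd \cite{BG1}, \cite{BG2} for $SU(d)$, and
to Benoist and de Saxc\'e \cite{BdS} in general.
For arbitrary generators, a quantitative bound was found by Dolgopyat
\cite{Dol}, and Varj\'u \cite[Theorem 6]{Var} proved that
$1-\|\pi_\lambda(\mu)\|\ge c(\log|\lambda|)^{-A}$ for large $\lambda$.
His exponent $A$ exceeds $1$ for every group, and it equals $2$ for $SU(2)$.
See \cite{SS} for bounds of this shape with calculable constants.
We obtain an explicit exponent below $1$ for every simple group.

\begin{thm}
\label{th_main}
Let $t=\dim G-\rk G$.
There is $c=c(\mu)>0$ such that for all $\lambda\ne0$
\begin{equation}
\label{eq_main}
1-\|\pi_\lambda(\mu)\|\ge
\frac{c}{(\log(|\lambda|+10))^{t/(t+1)}\,(\log\log(|\lambda|+10))^{54}}.
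\end{equation}
\end{thm}

The exponent is $2/3$ for $SU(2)$ and $6/7$ for $SU(3)$.
The number $t$ enters the proof only as a bound for a transcendence degree.

\begin{thm}
\label{th_trdeg}
Let $t\ge1$.
Suppose that $\Gamma$ has a finitely generated subgroup $\Gamma'$, not
virtually solvable, such that in some basis of $\fg\otimes\C$ the entries of
$\Ad(\Gamma')$ lie in a field of transcendence degree at most $t$ over $\Q$.
Then (\ref{eq_main}) holds with this $t$.
\end{thm}

For instance, the exponent is $1/2$ for the Clifford group together with a
rotation by any irrational multiple of $\pi$ about a coordinate axis.
The theorems have the following consequence.

\begin{cor}
\label{cr_mix}
Let $t$ be as in either theorem and let $0<b<(t+1)/(2t+1)$.
There is $C=C(\mu,b)$ such that for every $1$-Lipschitz function $\phi$ on $G$
and every $l\ge1$
\[
\Big|\int\phi\,d\mu^{*l}-\int_G\phi(x)\,dx\Big|\le C\exp(-l^{b}).
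\]
\end{cor}

In $SU(2)$ any $b<3/5$ is admissible, whereas Varj\'u's estimate gives the
exponent $1/3$; see Borda \cite{Bor}.

Two deep results are used without proof.
The first is \cite[Theorem 1.1]{Bre}.

\begin{thma}[Breuillard]
For each $d$ there is $N(d)$ with the following property.
If $F\subset GL_d(\C)$ is finite, symmetric, contains $1$ and generates a
group that is not virtually solvable, then $F^{N(d)}$ contains two elements
that freely generate a free group.
\end{thma}

The second is a less precise form of the strong arithmetic Nullstellensatz
stated in the introduction of \cite{DKS}.
The height of an integer polynomial is the logarithm of the largest absolute
value of a coefficient.

\begin{thmb}[D'Andrea, Krick, Sombra]
Let $V$ be an affine variety over $\Q$ of pure dimension $r$ and let $P_0$ be
an integer polynomial on the ambient space.
There is $C=C(V,P_0)$ with the following property.
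Let $P_1,\ldots,P_s$ be nonconstant integer polynomials of degree at most
$\ell$ and height at most $h$, and suppose that $P_0$ vanishes at their common
zeros in $V$.
Then
\[
aP_0^e=B_1P_1+\cdots+B_sP_s\quad\text{on }V,
\]
where $a\in\Z\setminus\{0\}$, $0\le e\le C\ell^{r+1}$, and the $B_i$ are
integer polynomials of degree at most $C\ell^{r+1}$ and height at most
$C\ell^r(h+\ell\log2s)$.
\end{thmb}

We use no sum-product estimate and no product theorem.
We do not prove the spectral gap conjecture.
The power of $\log|\lambda|$ in (\ref{eq_main}) reflects the exponent $r+1$
in Theorem B, which lets us control the walk at scale $e^{-k}$ for only about
$k^{1/(t+1)}$ steps.

\section{Notation and outline of the proof}

The notations $x\ll y$ and $x=O(y)$ both mean $|x|\le Cy$.
All constants may depend on $G$, on $\mu$ and on the auxiliary data
$\Gamma'$, $\mu'$, $c_0$.
Lifting $\mu$ to the universal cover, we assume that $G$ is simply connected.
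We realize $G$ as a group of unitary matrices.
The Hilbert--Schmidt norm then gives a bi-invariant distance on $G$ and an
invariant inner product on $\fg$.
The distance from $g$ to $1$ is $|g|$, and $gX$ stands for $\Ad(g)X$.

In a unitary representation, $\exp X$ acts as $e^{-iJ_X}$ with $J_X$
self-adjoint.
We view weights as elements of $\fg$, in such a way that a unit highest weight
vector $e_\lambda\in V_\lambda$ satisfies
$\la J_Xe_\lambda,e_\lambda\ra=\la X,\lambda\ra$.
Let $X_i$ be an orthonormal basis of $\fg$.
The Casimir operator $\sum J_{X_i}^2$ acts on $V_\lambda$ as
$c(\lambda)=|\lambda|^2+2\la\lambda,\rho\ra$, where $\rho$ is half the sum of
the positive roots.
The action on $L^2(G)$ is by left translations.

The \emph{energy} of a vector $v$ in a unitary representation is
\[
\EE(v)=\frac12\sum_g\mu(g)\|gv-v\|^2,
\]
and $\gamma(\lambda)$ is the least energy of a unit vector in $V_\lambda$.
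It is positive for $\lambda\ne0$, as $\Gamma$ is dense.
For each fixed $\omega\in\Gamma$ the triangle inequality gives
$\|\omega v-v\|^2\ll_\omega\EE(v)$.

The \emph{frequency} of a unit vector $v$ is the random variable $|\lambda|$,
where $\lambda$ is drawn with probability equal to the squared norm of the
$V_\lambda$-isotypic component of $v$.
We record three simple facts.
\begin{itemize}
\item[(F1)] If the frequency of $v$ lies in a set $I$ with probability at
least $p>0$, then $\gamma(\lambda)\le\EE(v)/p$ for some $\lambda$ with
$|\lambda|\in I$.
\item[(F2)] If $\|(\exp X)v-v\|\le\Lambda|X|$ for all $X$, then the frequency
has mean square $O(\Lambda^2)$.
\item[(F3)] If the frequency never exceeds $\Lambda$, then
$\|(\exp X)v-v\|\le\Lambda|X|$.
\end{itemize}

Let $\mu'$ be a symmetric probability measure with finite support in $\Gamma$,
and let $\mu'_n=e^{-n}\sum_jn^j\mu'^{*j}/j!$ be the law of its continuous time
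walk at time $n$.
As in \cite{GJS}, \cite{BG1} and \cite{BdS}, we derive a spectral bound from a
non-concentration estimate.
The point of the next statement is that the bound is linear in the time $n$,
even when $n$ is far smaller than $\log|\lambda|$.

\begin{prp}
\label{pr_main}
Fix $\mu'$ and $c_0>0$.
Let $N=|\lambda|$ be sufficiently large, and put $k=\log N$ and $K=\log k$.
Suppose that
\begin{equation}
\label{eq_record}
\gamma(\nu)\ge1.1\,\gamma(\lambda)\quad\text{whenever }0<|\nu|\le N^{3/4},
\end{equation}
and that for some $n$ with $K\le n\le k$
\begin{equation}
\label{eq_nc}
\mu'_n\{g:|g|\le N^{-1/4}\}\le e^{-c_0n}.
\end{equation}
Then $\gamma(\lambda)\ge n/(kK^{53})$.
\end{prp}

Hypothesis (\ref{eq_nc}) is supplied by the following lemma.
A version with an unspecified exponent is in \cite{Bre}, where it is also
deduced from Theorem A and an effective Nullstellensatz.

\begin{lem}
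\label{lm_nc}
Let $t$ and $\Gamma'=\la s_1,\ldots,s_m\ra$ be as in Theorem \ref{th_trdeg},
and let $\mu'$ be the law of a uniformly chosen letter $s_i^{\pm1}$.
There is $c_0>0$ such that (\ref{eq_nc}) holds with $n=k^{1/(t+1)}/K$ for all
large $N$.
\end{lem}

\begin{proof}
Let $u$ be the list of entries of the matrices $\Ad(s_i^{\pm1})$ in the given
basis, and let $V$ be the Zariski closure of $u$ over $\Q$.
It has pure dimension $r\le t$.
Each $z\in V$ defines a representation $\varphi_z$ of the free group on $m$
letters.

The virtually solvable subgroups of $GL_d(\C)$ satisfy a common nontrivial
law, because each has a solvable subgroup of bounded index and bounded derived
length (see \cite{Weh}).
The image of $\varphi_u$ contains a nonabelian free group.
So there is a word $w_0$ with $\varphi_u(w_0)\ne1$, such that
$\varphi_z(w_0)=1$ whenever $\varphi_z$ has virtually solvable image.
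Let $P_0(z)$ be an entry of $\varphi_z(w_0)-1$ with $P_0(u)\ne0$.

Put $\ell=\lceil3n\rceil$.
Let $\mathcal W$ be the set of words of length at most $\ell$ whose value in
$G$ is within $N^{-1/4}$ of $1$.
For $w\in\mathcal W$, the entries of $\varphi_z(w)-1$ are integer polynomials
in $z$ of degree at most $\ell$ and height $O(\ell)$.
Their values at $u$ are $O(N^{-1/4})$, so none is a nonzero constant.
Choose among them a basis $P_1,\ldots,P_s$ of their linear span.
Then $s\le\ell^{O(1)}$.
If $P_0$ vanished at the common zeros of the $P_i$ in $V$, we could evaluate
the identity of Theorem B at $u$ and get
\[
1\le\exp(O(\ell^{t+1}\log\ell))\,N^{-1/4}.
\]
This is false, since $\ell^{t+1}\log\ell=o(k)$.

Hence there is $z\in V$ such that $\varphi_z$ kills $\mathcal W$ and its image
is not virtually solvable.
By Theorem A and the nonamenability of the free group \cite{Kes}, the
Laplacian of the walk on $\ell^2$ of this image is bounded below by a constant
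$c>0$ independent of $z$.
Thus at time $n$ the random word lies in $\mathcal W$ with probability at most
$e^{-cn}$.
It is longer than $\ell$ with probability at most $e^{-n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_trdeg}]
It suffices to prove the lower bound for $\gamma$.
Indeed, $\mu*\mu$ satisfies the same hypotheses, and for this measure
$\gamma(\lambda)$ equals $1-\|\pi_\lambda(\mu)\|^2$.

Write $w(\lambda)=\log(|\lambda|+10)$.
Given $\lambda_0\ne0$, let $\lambda$ minimize $\gamma(\lambda)w(\lambda)^{1/2}$
subject to $0<|\lambda|\le|\lambda_0|$.
If $|\lambda|$ is large, then (\ref{eq_record}) holds because
$(4/3)^{1/2}>1.1$, and Proposition \ref{pr_main} and Lemma \ref{lm_nc} give
\[
\gamma(\lambda)\gg w(\lambda)^{-t/(t+1)}(\log w(\lambda))^{-54}.
\]
This is trivially true for bounded $|\lambda|$ as well.
Since $\gamma(\lambda_0)\ge\gamma(\lambda)(w(\lambda)/w(\lambda_0))^{1/2}$ and
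$t/(t+1)\ge1/2$, the same inequality holds for $\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
Take $X$ in a Cartan subalgebra on which the roots take distinct nonzero
values.
For generic $g\in G$, the element $gX$ has a nonzero component in each root
space, and then $X$ and $gX$ generate $\fg$.
Generating $\fg$ is an open condition.
So there are $a,g\in\Gamma$, with $a$ as close to $1$ as we wish, such that
the logarithms of $a$ and $gag^{-1}$ generate $\fg$.
Then $\Gamma'=\la a,gag^{-1}\ra$ is dense, by \cite[Theorem 2.1]{BrG}.
It is not virtually solvable, and it acts irreducibly on $\fg\otimes\C$.
This representation can therefore be written over the algebraic closure of its
trace field.

Let $\mathcal X$ be the Zariski closure of the set of pairs of conjugate
elements of the complex adjoint group.
It is irreducible, defined over $\Q$, and of dimension $2\dim G-\rk G$.
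Our pair has finite stabilizer under simultaneous conjugation, so generic
orbits in $\mathcal X$ have dimension $\dim G$.
Traces of words are invariant functions on $\mathcal X$ defined over $\Q$.
Hence any $\dim G-\rk G+1$ of them are algebraically dependent over $\Q$, and
so are their values at our pair.
Now apply Theorem \ref{th_trdeg}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr_mix}]
Let $\e=\exp(-l^b)$.
Convolution with the heat kernel at time $\e^2$ changes $\phi$ by $O(\e)$.
So the left hand side is
\[
\ll\e+\sum_{\lambda\ne0}(\dim V_\lambda)^2e^{-\e^2|\lambda|^2}
\|\pi_\lambda(\mu)\|^l.
\]
The terms with $|\lambda|>\e^{-2}$ contribute $O(\e)$.
The others contribute at most
$\e^{-O(1)}\exp(-l^{1-bt/(t+1)-o(1)})\ll\e$.
\end{proof}

It remains to prove Proposition \ref{pr_main}.
Here is the plan.
We choose a vector valued function $f$ on $G$ that optimizes a trade-off
between small energy and small entropy.
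By (\ref{eq_nc}), its entropy $H$ is $\gg n$.
Roughly speaking $H=\sum p_i$, where $p_i=O(1)$ is the contribution of the
scale $2^{-i}$.
An uncertainty principle shows that a vector $\psi$ of frequency $2^m$ detects
translations at one of the two scales $2^{-i}$ and $2^{-(m-i)}$, for each $i$.
Tensoring $f$ with copies of $\psi$ therefore removes entropy
$\gg\sum_ip_ip_{m-i}$.
By the choice of $f$, this is at most about $H\EE(\psi)$.
We also show that for every $m$ one can take
$\EE(\psi)\ll\gamma(\lambda)k/m$.
Summing over $m$ gives $H^2\le K^{O(1)}Hk\gamma(\lambda)$.

The following inequality is \cite[Theorem 1]{AY}.

\begin{lemc}[Araki, Yamagami]
If $A$ and $B$ are Hilbert--Schmidt operators between the same two Hilbert
spaces, then
\[
\|(AA^*)^{1/2}-(BB^*)^{1/2}\|_{HS}\le\sqrt2\,\|A-B\|_{HS}.
\]
\end{lemc}

\section{Vectors of prescribed frequency}

This section contains the uncertainty principle (Lemma \ref{lm_up}) and the
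proof of the following statement.

\begin{prp}
\label{pr_levels}
Let $\lambda,N,k,K$ be as in Proposition \ref{pr_main}, and assume
(\ref{eq_record}).
For every real $M$ with $K^{20}\le M\le N$ there is a dominant weight $\nu$
with
\[
K^{-7}M\le|\nu|\le K^7M\quad\text{and}\quad
\gamma(\nu)\ll\frac{k}{\log M}\,\gamma(\lambda).
\]
\end{prp}

In the lemmas $\lambda$ is any nonzero dominant weight and $N=|\lambda|$.
We use the coherent state transform (see Simon \cite{Sim})
\[
U_\lambda:V_\lambda\to L^2(G),\qquad
U_\lambda\psi(x)=(\dim V_\lambda)^{1/2}\la\psi,xe_\lambda\ra.
\]
It is an equivariant isometry.
Since $J_Xx=xJ_{x^{-1}X}$, Schur orthogonality gives, for a unit vector $\psi$,
\[
\sum_i\|U_\lambda J_{X_i}\psi-\la X_i,x\lambda\ra U_\lambda\psi\|_2^2
=\sum_i\|(J_{X_i}-\la X_i,\lambda\ra)e_\lambda\|^2=2\la\lambda,\rho\ra.
\]
Hence, in operator norm,
\begin{equation}
\label{eq_coh0}
\|U_\lambda J_X-\la X,x\lambda\ra U_\lambda\|\ll|X||\lambda|^{1/2}.
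\end{equation}
For self-adjoint $A$ and $B$, Duhamel's formula shows
$\|Ue^{-iA}-e^{-iB}U\|\le\|UA-BU\|$.
Thus
\begin{equation}
\label{eq_coh}
\|U_\lambda(\exp X)\psi-e^{-i\la X,x\lambda\ra}U_\lambda\psi\|_2
\ll|X||\lambda|^{1/2}.
\end{equation}

Let $c_1$ be a small and $C_1$ a large constant, both fixed in the next lemma.
A unit vector $\psi\in V_\lambda$ is \emph{$(L,\e)$-sensitive} if there are a
self-adjoint operator $A$ on $V_\lambda$ with $\|A\|\le1$ and an element
$v\in\fg$ with $c_1\le|v|\le C_1$, such that
$u_A(X)=\la A(\exp X)\psi,(\exp X)\psi\ra$ satisfies
\begin{equation}
\label{eq_sens}
|u_A(X)-u_A(0)-L\la v,X\ra|\le C_1L^2|X|^2+\e\qquad\text{for }|X|\le1/L.
\end{equation}

\begin{lem}
\label{lm_up}
The constants $c_1,C_1$ can be chosen so that the following holds.
If $\psi\in V_\lambda$ is a unit vector and $C_1\le L\le N^{1/2}$, then
\begin{itemize}
\item[(a)] $\psi$ is $(N/L,\,C_1LN^{-1/2})$-sensitive, or
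\item[(b)] $\psi$ is $(L,0)$-sensitive and $\|U_\lambda\psi\|_1\le1/10$.
\end{itemize}
\end{lem}

\begin{proof}
Write $U=U_\lambda$, $\xi(x)=x\lambda/N$ and $d\sigma=|U\psi(x)|^2dx$.
Partition $\fg$ into congruent cubes of diameter $1/L$.
Let $E$ run over those preimages of cubes under $\xi$ that have $\sigma(E)>0$,
and let $m_E$ be the $\sigma$-average of $\xi$ over $E$.
Consider the positive semidefinite operator
\[
\Sigma=L^2\sum_E\int_E(\xi-m_E)\otimes(\xi-m_E)\,d\sigma
\]
on $\fg$, whose trace is at most $1$.
Let $\kappa>0$ be a small constant.

Suppose first that $\tr\Sigma\ge\kappa^3$.
Take a unit vector $e\in\fg$ with $|\Sigma e|\gg\kappa^3$, and set
\[
f_E=1_EU\psi,\qquad f'_E=L\la e,\xi-m_E\ra f_E,\qquad
B=\sum_E\frac{i(f'_Ef_E^*-f_Ef_E'^*)}{\sigma(E)}.
\]
As $f'_E\perp f_E$ and $\|f'_E\|_2\le\|f_E\|_2$, the self-adjoint operator $B$
has norm at most $1$.
Let $|X|\le L/N$ and $\phi=e^{-iN\la X,\xi\ra}U\psi$.
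The term $E$ contributes $2\operatorname{Im}(\beta\bar\alpha)/\sigma(E)$ to
$\la B\phi,\phi\ra$, where
\[
\alpha=\int_Ee^{-iN\la X,\xi-m_E\ra}d\sigma,\qquad
\beta=\int_Ee^{-iN\la X,\xi-m_E\ra}L\la e,\xi-m_E\ra\,d\sigma.
\]
Expanding the exponentials and summing over $E$, we find
\[
\la B\phi,\phi\ra=-2\frac NL\la\Sigma e,X\ra+O\big((N|X|/L)^2\big).
\]
By (\ref{eq_coh}), $\phi$ is within $O(LN^{-1/2})$ of $U(\exp X)\psi$.
So (a) holds with $A=U^*BU$.

Suppose now that $\tr\Sigma<\kappa^3$.
Let $a:\fg\to[0,1]$ be a smooth function that equals $1$ within $\kappa/L$ of
some $m_E$, vanishes at distance at least $2\kappa/L$ from all $m_E$, and has
$j$-th derivatives $O((L/\kappa)^j)$ for $j=1,2$.
By Chebyshev's inequality, $a(\xi)=1$ outside a set of $\sigma$-measure
$\kappa$.

For any unit vector $\zeta\in\fg$, the average of $a((\exp X)\zeta)$ over
$|X|\le1/L$ is $O(\kappa)$, provided $L\ge1/\kappa$.
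Indeed, $(\exp X)\zeta=\zeta+[X,\zeta]+O(L^{-2})$, the linear map
$X\mapsto[X,\zeta]$ has norm $\gg1$, and only $O(1)$ of the points $m_E$ are
within $O(1/L)$ of $\zeta$.
So the relevant $X$ lie in $O(1)$ slabs of width $O(\kappa/L)$.

By invariance of Haar measure, $\int_Ga(\xi(x))dx\ll\kappa$.
Cauchy--Schwarz then gives $\|U\psi\|_1\ll\kappa^{1/2}$, which is below $1/10$
for small $\kappa$.
Moreover, the function $\chi(g)=\int a(g\xi)\,d\sigma$ satisfies
$\chi(1)\ge3/4$ and $\chi(\exp X_0)\le1/4$ for some $|X_0|\le1/L$.
So for some $g_0$ the gradient of $X\mapsto\chi(g_0\exp X)$ at $0$ has length
at least $L/2$.
Let $A=U^*a(g_0\xi)U$.
Then $u_A(X)=\chi(g_0\exp X)$, and (b) follows from Taylor's formula.
\end{proof}

\begin{lem}
\label{lm_vec}
There is $\e_1>0$ such that the following holds.
If $L\ge1$ and $\psi$ is $(L,\e_1)$-sensitive, then
$\gamma(\nu)\ll\EE(\psi)$ for some $\nu$ with $L\ll|\nu|\ll L$.
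\end{lem}

\begin{proof}
Let $\tau$ be a small constant, and let $\delta$ and $\e_1$ be small in terms
of $\tau$.
Take a smooth conjugation invariant function $b\ge0$ supported in
$\{|h|\le\delta/L\}$, with $\|b\|_2=1$ and $\|\nabla b\|_2\ll L/\delta$.
Put
\[
R_\psi=\Big(\int_Gb(h)^2(h\psi)(h\psi)^*dh\Big)^{1/2}.
\]
This is a unit vector in the representation $\operatorname{End}(V_\lambda)$,
and $R_{g\psi}=gR_\psi g^{-1}$.
It equals $(TT^*)^{1/2}$, where $T\phi=\int b(h)\phi(h)\,h\psi\,dh$ for
$\phi\in L^2(G)$.
Lemma C gives $\EE(R_\psi)\le2\EE(\psi)$.
We can also obtain $R_{g\psi}$ by keeping $\psi$ and replacing $b(h)$ by
$b(hg^{-1})$.
So Lemma C and (F2) show that the frequency of $R_\psi$ has mean square
$O(L^2/\delta^2)$.

Let $A,v$ be as in (\ref{eq_sens}), and take $X=\tau v/(L|v|)$ and $g=\exp X$.
Then
\[
2\|R_{g\psi}-R_\psi\|_{HS}\ge\tr A(R_{g\psi}^2-R_\psi^2)
\ge c_1\tau-O(\tau^2+\delta+\e_1)\ge c_1\tau/2.
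\]
By (F3), $g$ moves the part of $R_\psi$ of frequency at most $c_1L/8$ by at
most $c_1\tau/8$.
So the remaining part has norm at least $c_1\tau/16$.
With probability $\gg1$, the frequency is therefore between $c_1L/8$ and
$O(L)$.
Now use (F1).
\end{proof}

The next lemma will be iterated, so the constant $2$ in it matters.
The device of splitting $V_\lambda$ into two factors and resolving the smaller
one into coherent states is known from quantum de Finetti theorems
\cite{CKMR}.

\begin{lem}
\label{lm_half}
Let $K$ be large and $N\ge K^8$.
There is $\nu$ with
\[
K^{-3}N^{1/2}\le|\nu|\le K^3N^{1/2}\quad\text{and}\quad
\gamma(\nu)\le(2+O(K^{-2}))\gamma(\lambda).
\]
\end{lem}

\begin{proof}
Put $\tau=K^4$.
Round down the coordinates of $\lambda/\tau$ in the basis of fundamental
weights to get a dominant weight $\alpha$, and let $\beta=\lambda-\alpha$.
Then $|\alpha|\ll N/\tau$, $|\lambda-\tau\alpha|\ll\tau$ and $|\beta|\ge N/2$.
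Embed $V_\lambda$ in $V_\alpha\otimes V_\beta$, and let
$W=U_\alpha\otimes1:V_\alpha\otimes V_\beta\to L^2(G;V_\beta)$.
For $\phi\in V_\alpha\otimes V_\beta$ define
\[
F_\phi(y)=\big(W\phi(y)\,W\phi(y)^*\big)^{1/2}\in\operatorname{End}(V_\beta).
\]
The map $\phi\mapsto F_\phi\in L^2(G)\otimes\operatorname{End}(V_\beta)$
preserves norms and is $G\times G$-equivariant.
Lemma C, applied at each $y$, gives
\begin{equation}
\label{eq_lip}
\|F_\phi-F_{\phi'}\|\le\sqrt2\,\|W\phi-zW\phi'\|
\end{equation}
for every function $z$ on $G$ of modulus $1$.

Let $\psi\in V_\lambda$ be a unit vector of energy $\gamma(\lambda)$ and let
$F=F_\psi$.
For the diagonal action, (\ref{eq_lip}) gives $\EE(F)\le2\gamma(\lambda)$.
Let $\Lambda_1,\Lambda_2,\Lambda$ be the frequencies of $F$ for the first
factor of $G\times G$, the second factor and the diagonal.
The corresponding projections commute, so these variables have a joint
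distribution, and $\Lambda\ge\Lambda_2-\Lambda_1$.
By (F1) it suffices to show that each of the events
\[
\Lambda_1>N^{1/2}/(2K),\qquad\Lambda>K^3N^{1/2},\qquad
\Lambda_2\le N^{1/2}/K
\]
has probability $O(K^{-2})$.

For the first event, combine (\ref{eq_coh}) for $\alpha$ with (\ref{eq_lip})
and (F2).
This shows that $\Lambda_1$ has mean square $O(|\alpha|)=O(N/K^4)$.

For the second, note that every unit vector $\phi\in V_\lambda$ satisfies
\begin{align*}
\sum_i\|(J_{X_i}-\tau J_{X_i}\otimes1)\phi\|^2
&=c(\lambda)-\tau\big(c(\lambda)+c(\alpha)-c(\beta)\big)+\tau^2c(\alpha)\\
&=|\lambda-\tau\alpha|^2+2\la\lambda,\rho\ra+(2\tau^2-4\tau)\la\alpha,\rho\ra
\ll\tau N.
\end{align*}
Together with (\ref{eq_coh0}) for $\alpha$, this shows that
$WJ_X-\tau\la X,y\alpha\ra W$ has norm $O(|X|(\tau N)^{1/2})$ on $V_\lambda$.
By Duhamel's formula, (\ref{eq_lip}) and (F2), $\Lambda$ has mean square
$O(K^4N)$.

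For the third, each $F(y)$ has rank at most one.
So it is enough to bound, for a unit vector $v\in V_\beta$, the probability
$p(v)$ that $v\otimes\bar v$ has frequency at most $N^{1/2}/K$.
Restrict to a principal $SU(2)$, and write $S_d$ for its irreducible
representation of dimension $d$.
Representations of $G$ of frequency at most $N^{1/2}/K$ contain $S_d$ only for
$d\le D$, where $D\ll N^{1/2}/K$.
Let $P$ be the projection onto these types.
By the Clebsch--Gordan rule, $P$ has rank at most $D^2$ on
$S_d\otimes\bar S_{d'}$.
Its partial trace over the second factor is a scalar, hence at most $D^2/d$.
So $P$ has expectation at most $D^2/d$ in every product state on
$S_d\otimes\bar S_{d'}$.
If $v_d$ is the $S_d$-isotypic component of $v$, we get
\[
p(v)\le\|P(v\otimes\bar v)\|^2\le D^2\sum_d\|v_d\|^2/d.
\]
Since $p(gv)=p(v)$, we may average the right hand side over the translates
$gv$, $g\in G$.
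This gives $p(v)\le D^2s/\dim V_\beta$, where $s$ is the number of irreducible
$SU(2)$-summands of $V_\beta$.

By Weyl's formula, the character of $V_\beta$ on the principal $SU(2)$ is
\[
\prod_{a>0}\frac{[\la\beta+\rho,a^\vee\ra]}{[\la\rho,a^\vee\ra]},\qquad
[r]=z^{r-1}+z^{r-3}+\cdots+z^{1-r},
\]
where $a$ runs over the positive roots.
One of the numbers $\la\beta+\rho,a^\vee\ra$ is $\gg N$, so every coefficient
of the numerator is $O(\dim V_\beta/N)$.
The denominator has nonnegative integer coefficients, so the same bound holds
for the coefficients of the character.
As $s$ is the sum of the coefficients of $z^0$ and $z^1$, we conclude that
$p(v)\ll D^2/N\ll K^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr_levels}]
Let $\psi\in V_\lambda$ be a unit vector of energy $\gamma(\lambda)$.
We first rule out case (b) of Lemma \ref{lm_up}.
The function $|U_\lambda\psi|\in L^2(G)$ has energy at most $\gamma(\lambda)$.
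By (\ref{eq_coh}) and (F2), its frequency has mean square $O(N)$.
In case (b) the frequency is $0$ with probability at most $1/100$.
It then lies in $(0,N^{3/4}]$ with probability at least $0.98$, and (F1)
contradicts (\ref{eq_record}).

So (a) holds for all $L$ with $C_1\le L\le\e_1N^{1/2}/C_1$.
By Lemma \ref{lm_vec}, for every $M'\in[N^{1/2},N]$ there is $\nu_0$ with
$M'\ll|\nu_0|\ll M'$ and $\gamma(\nu_0)\ll\gamma(\lambda)$.
Take $M'=M^{2^r}$ for a suitable integer $r\ge0$.
Then $2^r\le k/\log M$, and so $r\ll K$.
Apply Lemma \ref{lm_half} $r$ times to get $\nu_1,\ldots,\nu_r$.
By induction, $|\nu_i|$ is within a factor $K^7$ of $M^{2^{r-i}}$, which also
justifies each application.
Finally
$\gamma(\nu_r)\ll(2+O(K^{-2}))^r\gamma(\lambda)\ll2^r\gamma(\lambda)$.
\end{proof}

\section{Entropy with side information}

A \emph{field} is a unit vector $f\in L^2(G;\HH)$, where $\HH$ is any finite
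dimensional Hilbert space.
The group acts by $(gf)(x)=f(g^{-1}x)$.
A field defines a random point $\bx\in G$ with density $\|f(x)\|^2$, together
with a quantum system $\sR$ in the state $f(\bx)/\|f(\bx)\|$.
Let $Z$ be a random variable with finitely many values, whose law given $\bx$
is prescribed.
Its conditional entropy given $\sR$ is
\[
H(Z|\sR)=\sum_zS(\Phi_z)-S\Big(\sum_z\Phi_z\Big),\qquad
\Phi_z=\int_G{\bf P}(Z=z|x)f(x)f(x)^*dx,
\]
where $S(\Phi)=-\tr\Phi\log\Phi$.
Put $H(Z|Z',\sR)=H(Z,Z'|\sR)-H(Z'|\sR)$.
We use the following standard properties, which rest on strong subadditivity
\cite{LR}; see \cite[Chapter 11]{Wil}.
\begin{itemize}
\item $0\le H(Z|Z',\sR)\le H(Z|Z')$.
\item $H(Z|Z',\sR)$ is the average over $z'$ of the entropies computed
conditionally on the event $Z'=z'$.
\item Conditional entropy does not decrease if part of the conditioning is
discarded, or is replaced by the outcome of a measurement on it.
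\end{itemize}

We split entropy into contributions of dyadic scales, as is common in fractal
geometry (see for example \cite{Hoc}).
To avoid boundary effects we use random hyperplanes in place of a fixed grid.
View $G$ inside the Euclidean space of matrices, and fix $r_0$ with
$G\subset B(0,r_0-2)$.
A \emph{cut} is a half-space $\{y:\la y,e\ra\ge s\}$, where $e$ is uniform on
the unit sphere and $s$ is independent and uniform in $[-r_0,r_0]$.
It separates two given points of $B(0,r_0)$ with probability $c_2$ times their
distance, for a constant $c_2>0$.
Its boundary meets a given ball of radius $r$ with probability at most $r$.

Take an infinite sequence of independent cuts, independent of $\bx$.
The first $q$ cuts divide space into convex cells.
For $x\in G$ and $r\le1$ we have
\begin{equation}
\label{eq_cell}
{\bf P}\big(\text{the cell of $x$ is not contained in }B(x,r)\big)\ll e^{-crq}.
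\end{equation}
To see this, cover the sphere of radius $r$ about $x$ by $O(1)$ balls of
radius $c_2r/2$ centred on it.
Each cut separates a given one of these balls from $x$ with probability
$\gg r$.
If every ball is separated from $x$ by some cut, then the cell lies in
$B(x,r)$ by convexity.
From now on cells are intersected with $G$.
By (\ref{eq_cell}), the diameter of the cell of $\bx$ has mean square
$O(q^{-2})$.

Let $Y_i\in\{0,1\}$ record whether $\bx$ lies in the $i$-th cut.
Define
\[
h_f(q)=H(Y_1,\ldots,Y_q|\sR),\qquad D_f(q)=H(Y_{q+1}|Y_1,\ldots,Y_q,\sR).
\]
Here and below, entropies are computed for fixed cuts and then averaged over
the cuts.
We have $h_f(q)=\sum_{i<q}D_f(i)$.
The sequence $D_f(q)$ is nonnegative, and it is nonincreasing because the cuts
are exchangeable.
A new cut contributes only if it splits the current cell, so
\begin{equation}
\label{eq_D}
D_f(q)\ll1/q
\end{equation}
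uniformly in $f$.

\begin{lem}
\label{lm_ent}
For every field $f$, every integer $q\ge1$ and every $n>0$,
\[
h_f(q)\ge-\log\sum_g\mu'_n(g)e^{-c_2q|g|}-O(n\EE(f)).
\]
\end{lem}

\begin{proof}
Fix the first $q$ cuts.
Let $f_a\in L^2(G)$ be the coordinates of $f$ in an orthonormal basis of $\HH$.
Put $\Xi=\sum_af_af_a^*$ and $\Xi'=\sum_E1_E\Xi1_E$, where $E$ runs over the
cells.
For $Z=(Y_1,\ldots,Y_q)$, the operator $\Xi$ has the same nonzero eigenvalues
as $\sum\Phi_z$, and the blocks of $\Xi'$ have the same nonzero eigenvalues as
the $\Phi_z$.
We work on the range $\mathcal V$ of $\Xi'$, which is finite dimensional and
contains the range of $\Xi$.
Since $\log\Xi'$ is block diagonal,
\[
H(Z|\sR)=S(\Xi')-S(\Xi)=\tr\Xi(\log\Xi-\log\Xi').
\]
For a positive definite $M$ on $\mathcal V$, the Gibbs variational principle
and the Golden--Thompson inequality (see \cite{Car}) bound this below by
$\tr\Xi\log M-\log\tr\Xi'M$.

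Let $\Delta=1-\sum\mu'(g)g$ on $L^2(G)$, and let $M$ be the compression of
$e^{-n\Delta}$ to $\mathcal V$.
By the operator Jensen inequality, $\log M$ dominates the compression of
$-n\Delta$.
Hence $\tr\Xi\log M\ge-n\la\Delta f,f\ra\ge-O(n\EE(f))$.
Finally, the expectation of $\tr\Xi'M$ over the cuts is
\[
\sum_g\mu'_n(g)(1-c_2|g|)^q\la gf,f\ra,
\]
and the lemma follows from the concavity of the logarithm.
\end{proof}

Let $K$ be large, $k=e^K$ and $Q=\lceil K^{48}\rceil$.
For a field $f$ and a unit vector $\psi$ in an irreducible representation,
define a new field
\[
f^\psi(x)=f(x)\otimes(x^{-1}\psi)^{\otimes Q}
\otimes(\overline{x^{-1}\psi})^{\otimes Q}.
\]
Then $\la gf^\psi,f^\psi\ra=\la gf,f\ra\,|\la g\psi,\psi\ra|^{2Q}$, whence
\begin{equation}
\label{eq_twist}
\EE(f^\psi)\le\EE(f)+2Q\EE(\psi).
\end{equation}
The law of $\bx$ is unchanged and the side information has grown, so
$D_{f^\psi}(q)\le D_f(q)$ for all $q$.
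At scales where $\psi$ is sensitive, more is true.

\begin{lem}
\label{lm_gain}
Let $L\ge1$.
Suppose that $\psi$ is $(L,K^{-23})$-sensitive and $\EE(\psi)\le K^{-46}$.
If $K^5L\le q\le K^{22}L$, then every field $f$ satisfies
\[
D_{f^\psi}(q)\le2D_f(16q)+O(k^{-2}q^{-1}).
\]
\end{lem}

\begin{proof}
Let $Z=(Y_1,\ldots,Y_q)$.
We first use $Z$, the first $q$ cuts and the $Q$ copies of $\bx^{-1}\psi$ to
locate $\bx$.
As $\Ad(\Gamma)$ is irreducible, there is a fixed finite set
$\Omega\subset\Gamma$ with
$\max_{\omega\in\Omega}|\la v,\omega X\ra|\gg|v||X|$ for all $v,X\in\fg$.

Choose, measurably, a point $x_0$ in the cell given by $Z$.
By (\ref{eq_cell}), outside an event of probability $O(e^{-cK^2})$ we have
$x_0\bx^{-1}=\exp X$ with $|X|\ll K^2/q$.
Apply $x_0$ to each copy, turning it into $(\exp X)\psi$.
Let $A,v$ be as in (\ref{eq_sens}).
Since $\|\omega\psi-\psi\|\ll K^{-23}$ for $\omega\in\Omega$, the observable
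$\omega^{-1}A\omega$ has expectation
\[
u_A(\omega X)+O(K^{-23})=u_A(0)+L\la v,\omega X\ra+O\Big(\frac L{Kq}\Big).
\]
Measure each of these observables on its own $\lfloor Q/|\Omega|\rfloor$
copies, and let $m_\omega$ be the mean of the outcomes.
By Hoeffding's inequality, outside an event of probability $O(e^{-cK^2})$ each
$m_\omega$ is within $K^{-23}\le L/(Kq)$ of its expectation.
Let $\hat X$ minimize
$\max_\omega|m_\omega-u_A(0)-L\la v,\omega\hat X\ra|$, and put
$\hat x=\exp(-\hat X)x_0$.
Outside the two exceptional events, $|\hat X-X|\ll1/(Kq)$.

Let $W=(Z,\hat x)$ and $\mathcal B=B(\hat x,1/(30q))$.
Let $\iota=0$ if $\bx\in\mathcal B$, and $\iota=1$ otherwise.
We have shown that ${\bf P}(\iota=1)\ll k^{-4}$.
For fixed cuts, $W$ takes finitely many values, and its law given $\bx$
depends only on the first $q$ cuts.

Let $Z'=(Y_{q+1},\ldots,Y_{16q})$ and $Y=Y_{16q+1}$.
Let $\sR$ be the system of $f$, and put
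\[
\Theta={\bf E}\sum_w{\bf P}(W=w,\iota=0)\,H(Y|\sR;\,W=w,\iota=0),
\]
where the expectation is over the cuts.
For each $w$, with probability at least $1/2$ none of the $15q$ hyperplanes
defining $Z'$ meets $\mathcal B$.
In that case $Z'$ is constant on the event $\{W=w,\iota=0\}$.
The summands in $\Theta$ do not depend on these $15q$ cuts.
Therefore
\[
D_f(16q)=H(Y|Z,Z',\sR)\ge H(Y|W,\iota,Z',\sR)\ge\Theta/2.
\]

On the other hand, $D_{f^\psi}(q)\le H(Y|W,\sR)$, because $\hat x$ comes from
a measurement on the added factors.
Write $\e_w={\bf P}(\iota=1|W=w)$.
By the chain rule,
\begin{align*}
H(Y|\sR;\,W=w)&\le H(\iota;\,W=w)+H(Y|\iota,\sR;\,W=w)\\
&\le(1-\e_w)H(Y|\sR;\,W=w,\iota=0)+O(\e_w^{1/2}).
\end{align*}
The left hand side vanishes unless the cut defining $Y$ splits the cell given
by $Z$.
This has probability at most the diameter $d$ of the cell.
By Cauchy--Schwarz,
\[
D_{f^\psi}(q)\le\Theta+O\big({\bf E}(d\,\e_W^{1/2})\big)
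\le\Theta+O(q^{-1}k^{-2}).\qedhere
\]
\end{proof}

\section{Proof of Proposition \ref{pr_main}}

Let $T=2^I$ be the power of two with $N^{1/2}/2<T\le N^{1/2}$.
By (\ref{eq_nc}) and $n\le k$,
\[
\sum_g\mu'_n(g)e^{-c_2T|g|}\le2e^{-c_0n}.
\]
So Lemma \ref{lm_ent} provides a constant $c_3>0$ such that
$h_f(T)\ge c_0n/2\ge1$ for all fields with $\EE(f)\le c_3$.
By (\ref{eq_D}), $h_f(T)\ll k$ for every field.

Among the fields with $\EE(f)\le c_3$, choose one for which
\begin{equation}
\label{eq_opt}
\log h_f(T)+K^2\EE(f)
\end{equation}
is within $k^{-2}$ of its infimum.
For the constant field, (\ref{eq_opt}) is at most $K+O(1)$.
Hence $\EE(f)\ll1/K$.
Put $H=h_f(T)$, so that $c_0n/2\le H\ll k$.
It suffices to derive a contradiction from the assumption
\begin{equation}
\label{eq_contra}
\gamma(\lambda)\le\frac H{kK^{52}}.
\end{equation}

Set
\[
\delta_i=2^iD_f(2^i),\qquad
p_i=\max\{0,\ \delta_{i+1}/2-\delta_{i+4}/8\}.
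\]
These numbers are $O(1)$ by (\ref{eq_D}).
Since $D_f$ is nonincreasing, $\sum_{i<I}\delta_i\ge H-O(1)$.
Let $i_0=\lceil c_4H\rceil$, where $c_4>0$ is a small constant.
Then
\begin{equation}
\label{eq_mass}
\sum_{i_0\le i<I}p_i\ge\frac38\sum_{i_0\le i<I}\delta_i-O(1)\ge\frac H4.
\end{equation}
Note that $i_0\gg K$.
Call $(i,j)$ \emph{admissible} if $i_0\le i<j<I$ and $2^{j-i}\ge K^{60}$.

Fix an integer $m$ with $2i_0\le m\le2I$.
Apply Proposition \ref{pr_levels} with $M=2^mK^{-30}$.
We get a weight $\nu$ and a unit vector $\psi\in V_\nu$ with
\[
2^mK^{-37}\le|\nu|\le2^mK^{-23},\qquad
\EE(\psi)\ll\frac km\gamma(\lambda)\ll K^{-52},
\]
where we used (\ref{eq_contra}) and $m\gg H$.
By (\ref{eq_twist}), $\EE(f^\psi)\ll1/K$.
So $f^\psi$ competes in (\ref{eq_opt}), and
\[
\log h_{f^\psi}(T)\ge\log H-2K^2Q\EE(\psi)-k^{-2}.
\]
It follows that
\begin{equation}
\label{eq_upper}
H-h_{f^\psi}(T)\ll\frac{HK^{50}k\gamma(\lambda)}m+\frac1k.
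\end{equation}

The left hand side of (\ref{eq_upper}) equals $\sum_{0\le i<I}g_i$ plus the
nonnegative term $D_f(0)-D_{f^\psi}(0)$, where
\[
g_i=\sum_{2^i\le q<2^{i+1}}\big(D_f(q)-D_{f^\psi}(q)\big)\ge0.
\]
If Lemma \ref{lm_gain} applies with $q=2^i$, then monotonicity gives
\[
g_i\ge2^i\big(D_f(2^{i+1})-D_{f^\psi}(2^i)\big)
\ge\delta_{i+1}/2-\delta_{i+4}/8-O(k^{-2}),
\]
and so $g_i\ge p_i-O(k^{-2})$.

Let $(i,j)$ be admissible with $i+j=m$, and put $L=2^iK^{-15}$.
Then $L\ge C_1$ and
\[
L^2/|\nu|\le K^{-53},\qquad 2^jK^{-22}\le|\nu|/L\le2^jK^{-8}.
\]
By Lemma \ref{lm_up}, $\psi$ is $(L,K^{-23})$-sensitive or
$(|\nu|/L,K^{-23})$-sensitive.
Thus Lemma \ref{lm_gain} applies with $q=2^i$ or with $q=2^j$.
In either case
\[
p_ip_j\ll\min\{p_i,p_j\}\le g_i+g_j+O(k^{-2}).
\]
Distinct admissible pairs with sum $m$ are disjoint, and there are $O(k)$ of
them.
So (\ref{eq_upper}) yields
\[
\sum_{\substack{(i,j)\ \mathrm{admissible}\\ i+j=m}}p_ip_j
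\ll\frac{HK^{50}k\gamma(\lambda)}m+\frac1k.
\]

The numbers $p_i$ do not depend on $m$, so we may sum over $m$.
For each $i$, only $O(\log K)$ indices $j$ have $2^{|j-i|}<K^{60}$.
Since $H\gg K$, (\ref{eq_mass}) shows that the left hand sides add up to
$\gg H^2$.
As $\sum1/m\ll K$, we obtain with (\ref{eq_contra})
\[
H^2\ll HK^{51}k\gamma(\lambda)+1\le H^2/K+1.
\]
This is impossible for large $N$.
Hence $\gamma(\lambda)>H/(kK^{52})\ge n/(kK^{53})$, and the proposition is
proved.
\qed

\end{document}
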